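\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gr}{+\mathrm{gr}}
\newcommand{\fop}{\mathfrak{p}}
\newcommand{\foq}{\mathfrak{q}}
\newcommand{\Lbar}{\overline{L}}

\begin{document}

\title[Tight closure and plus closure by counting]
{Tight closure and plus closure in dimension two: a counting proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short algebraic proof of Brenner's theorem that tight closure,
plus closure and graded plus closure agree for homogeneous ideals in a
two-dimensional $\NN$-graded domain of finite type over
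$\overline{\FF}_p$. The proof applies the pigeonhole principle to modules
over a finite ring. It also gives $I^*=I^+$ for all ideals when there is
no grading.
\end{abstract}

\maketitle

\noindent
Mathematics Subject Classification (2020): 13A35; 13B22; 13C14

\section*{Introduction}

Hochster's ``tantalizing question'' asks whether every containment in a
tight closure is explained by a finite extension of the ring. Let $R$ be a
Noetherian domain of characteristic $p>0$, let $I=(f_1,\ldots,f_n)$ be an
ideal, and write $I^{[q]}=(f_1^q,\ldots,f_n^q)$, where $q$ always stands
for a power of $p$. An element $f\in R$ lies in the tight closure $I^*$ if
some $c\neq 0$ satisfies
$$cf^q\in I^{[q]}\quad\text{for all } q .$$
It lies in the plus closure $I^+$ if $f\in IS$ for a finite extension
domain $S$ of $R$. When $R$ is $\NN$-graded and $S$ can be taken
$\NN$-graded, with $R$ as a graded subring, $f$ lies in the graded plus
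closure $I^{\gr}$. One always has $I^{\gr}\subseteq I^+\subseteq I^*$.

K.~Smith \cite{smith} obtained $I^*=I^+$ for parameter ideals in excellent
local domains. H.~Brenner \cite[Theorem 4.2]{brenner} proved
$I^*=I^{\gr}=I^+$ for homogeneous ideals in two-dimensional $\NN$-graded
domains of finite type over $\overline{\FF}_p$. Starting from this theorem,
G.~Dietz \cite{dietz} reached the inhomogeneous $R_+$-primary ideals of
such rings in the standard-graded case. The equality fails in general, as
Brenner and P.~Monsky showed \cite{brennermonsky}; they left open whether
it holds for all algebras of finite type over a finite field.

The proof in \cite{brenner}, also surveyed in \cite{survey}, passes through
solid closure to a question about the affineness of a torsor over a
projective curve. It settles that question with A.~Langer's theorem on
strong Harder--Narasimhan filtrations \cite{langer}, ampleness criteria
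for vector bundles, the boundedness of semistable bundles, and the
trivialization theorem of H.~Lange and U.~Stuhler \cite{langestuhler}.

We prove Brenner's theorem here without any of these tools (Theorem
\ref{main}). Apart from textbook commutative algebra, the only result we
quote is the existence of test elements. Nothing is assumed about $R_0$,
so the trivial grading is allowed, and we obtain $I^*=I^+$ for every ideal
in every two-dimensional domain of finite type over $\overline{\FF}_p$. We
know of no earlier proof of this ungraded statement.

The idea is to compare the equations $f^q=\sum_i a_if_i^q$ for two values
of $q$. The syzygy modules of $f_1^q,\ldots,f_n^q$ all have the same size
modulo a fixed pair of parameters, so over a finite field two of these
reductions coincide. Lifting this coincidence gives a linear map from the
solutions for some $q$ to the solutions for a larger $q'$. The Frobenius
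is a second map between these solution sets. A solution on which the two
maps agree is integral over $R$, and it generates the required extension.

The ingredients have known sources. Syzygies of Frobenius powers, and the
search for a repetition among them over a finite field, are central to
\cite{brenner}; there the repetition occurs only in a strongly semistable
subquotient of degree zero. The lifting argument is due to
J.-M.~Maranda \cite{maranda} and was adapted to Cohen--Macaulay modules by
E.~Dieterich \cite{dieterich} and Y.~Yoshino \cite[Chapter 6]{yoshino}.
The uniform annihilation of $\Ext$ on which it rests is known from work of
H.-J.~Wang \cite{wang} and of S.~Iyengar and R.~Takahashi
\cite{iyengartakahashi}. Langer \cite[Lemma 1.8]{langerchern} uses such
annihilators to estimate Frobenius pull-backs of reflexive modules on
normal surfaces. Equating the Frobenius with a linear map is the device of
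\cite{langestuhler} and of the equational lemma of
\cite{hochsterhunekebig,hunekelyubeznik}. Our contribution is to combine
these ideas so that they apply to the whole syzygy module at once, and no
filtration is needed.

Section \ref{pre} fixes notation and provides the parameters and the
lifting lemma, with proofs. Section \ref{repetition} produces the linear
map (Proposition \ref{map}), and Section \ref{equation} turns it into an
integral solution (Proposition \ref{solution}). The theorem is deduced in
Section \ref{closures}.

\section{Preliminaries}
\label{pre}

Let $R$ be a Noetherian domain of characteristic $p$, let
$f,f_1,\ldots,f_n$ be non-zero elements with $n\geq 1$, and let
$I=(f_1,\ldots,f_n)$. We set
$$V_q=\{(a_0,\ldots,a_n)\in R^{n+1}:\ a_0f^q=a_1f_1^q+\cdots+a_nf_n^q\}$$
and write $\pi$ for the projection to the coordinate $a_0$. The image
$\pi(V_q)$ is the ideal $I^{[q]}:f^q$. The kernel $E_q$ of $\pi$ on $V_q$
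is the syzygy module in the exact sequence
\begin{equation}\label{syz}
0\longrightarrow E_q\longrightarrow R^n
\xrightarrow{f_1^q,\ldots,f_n^q} R\longrightarrow R/I^{[q]}
\longrightarrow 0 .
\end{equation}

A \emph{test element} is a non-zero $c\in R$ such that
$cg^q\in\mathfrak a^{[q]}$ for all ideals $\mathfrak a$, all
$g\in\mathfrak a^*$ and all $q$. We use the following basic theorem of
M.~Hochster and C.~Huneke \cite[Theorem 6.1]{hochsterhuneketest}, which
holds in all dimensions; see also \cite[Chapter 2]{huneke}.

\begin{theorem}\label{test}
Let $R$ be a domain of finite type over a field of characteristic $p$. If
$d\neq 0$ and $R_d$ is regular, then some power of $d$ is a test element.
\end{theorem}

\begin{lemma}\label{parameters}
Let $R$ be a two-dimensional normal domain of finite type over a finite
field $k$. There is a polynomial subring $A=k[x,y]$, over which $R$ is
finite and projective, such that $x$ and $y$ are test elements and
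annihilate $\Ext^3_R(M,N)$ for all $R$-modules $M$ and $N$.
\end{lemma}

\begin{proof}
Let $d\neq 0$ be such that $R_d$ is regular, hence smooth over $k$. We
first show that one power of $d$ annihilates all the modules
$\Ext^3_R(M,N)$. Put $P=R\otimes_kR$, and extend the multiplication map to
an exact sequence of $P$-modules
$$0\longrightarrow Z\longrightarrow P^m\longrightarrow P\longrightarrow R
\longrightarrow 0 .$$
The diagonal of a smooth surface is locally defined by a regular sequence
of length two. So $Z$ is free at every prime of $P$ not containing
$d\otimes 1$. A surjection $P^h\to Z$ therefore splits after inverting
$d\otimes1$, and multiplication by some $d^l\otimes 1$ on $Z$ factors
through $P^h$.

As a sequence of right $R$-modules the above sequence splits, since $R$
and $P$ are free. It thus stays exact under $-\otimes_RM$. Moreover
$P\otimes_RM=R\otimes_kM$ is a free left $R$-module. Hence
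$\Ext^3_R(M,N)=\Ext^1_R(Z\otimes_RM,N)$, and multiplication by $d^l$ on
$Z\otimes_RM$ factors through a free module. So $d^l$ annihilates
$\Ext^3_R(M,N)$.

Let $J$ be the ideal consisting of $0$ and the test elements that
annihilate all $\Ext^3_R(M,N)$. By Theorem \ref{test} and what we just
proved, $J$ contains a power of each element vanishing on the singular
locus. As $R$ is normal, this locus is a finite set of closed points, so
$R/J$ is a finite ring. Take a Noether normalization
$k[x_0,y_0]\subseteq R$. Two distinct powers of $x_0$ agree in $R/J$; let
$x\in J$ be their difference, and obtain $y\in J$ from $y_0$ in the same
way. Then $R$ is finite over $A=k[x,y]$. Being normal of dimension two,
$R$ is Cohen--Macaulay, and hence projective over $A$.
\end{proof}

The next lemma is Maranda's lifting argument.

\begin{lemma}\label{lift}
Let $E$ and $E'$ be $R$-modules. Suppose that $x,y\in R$ annihilate
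$\Ext^1_R(E,N)$ for all $N$, that $x$ is a non-zerodivisor on $E'$, and
that $y$ is a non-zerodivisor on $E'/x^2E'$. Then for each homomorphism
$\alpha:E\to E'/(x^2,y^2)E'$ there is a homomorphism $\varphi:E\to E'$
that agrees with $\alpha$ modulo $(x,y)E'$.
\end{lemma}

\begin{proof}
Let $z\in\{x,y\}$ be a non-zerodivisor on a module $N$, and consider
$$\begin{CD}
0 @>>> N @>{z^2}>> N @>>> N/z^2N @>>> 0\\
@. @V{z}VV @| @VVV @.\\
0 @>>> N @>{z}>> N @>>> N/zN @>>> 0.
\end{CD}$$
A map $E\to N/z^2N$ has an obstruction class $\delta\in\Ext^1_R(E,N)$ to
being lifted to $N$. By the diagram, the obstruction class of the induced
map $E\to N/zN$ is $z\delta=0$, so the induced map does lift. Apply this
to $\alpha$ with $N=E'/x^2E'$ and $z=y$, and then to the resulting map
$E\to E'/x^2E'$ with $N=E'$ and $z=x$.
\end{proof}

\section{A repetition among the syzygy modules}
\label{repetition}

No grading is involved in this section.

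\begin{proposition}\label{map}
Let $R$ be a two-dimensional normal domain of finite type over a finite
field $k$, and suppose that $f\in I^*$. Then there are $q<q'$ and an
$R$-linear map $\psi:V_q\to V_{q'}$ with $\pi\psi=\pi$.
\end{proposition}

\begin{proof}
Take $A=k[x,y]$ as in Lemma \ref{parameters}, and let $\rho$ be the rank
of $R$ over $A$. By \eqref{syz}, $x$ and $y$ annihilate
$\Ext^1_R(E_q,N)=\Ext^3_R(R/I^{[q]},N)$ for all $N$. Since $A$ has global
dimension two, \eqref{syz} also shows that $E_q$ is a projective
$A$-module of rank $(n-1)\rho$. Hence Lemma \ref{lift} applies to any two
of the modules $E_q$, and
$$\overline{E}_q=E_q/(x^2,y^2)E_q$$
has dimension $4(n-1)\rho$ over $k$, whatever the value of $q$.

As $x$ and $y$ are test elements, we can choose $u_q,v_q\in V_q$ with
$\pi(u_q)=x$ and $\pi(v_q)=y$. Put
$$w_q=yu_q-xv_q\in E_q .$$
The pair $(\overline{E}_q,\overline{w}_q)$ is a module of fixed finite
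cardinality over the finite ring $R/(x^2,y^2)$, together with a marked
element. There are only finitely many such pairs up to isomorphism. So for
some $q<q'$ there is an isomorphism $\overline{E}_q\to\overline{E}_{q'}$
taking $\overline{w}_q$ to $\overline{w}_{q'}$. Lemma \ref{lift} now gives
$\varphi:E_q\to E_{q'}$ with
$$\varphi(w_q)=w_{q'}+yg-xh\quad\text{for some } g,h\in E_{q'} .$$
After replacing $u_{q'}$ by $u_{q'}+g$ and $v_{q'}$ by $v_{q'}+h$, we have
$\varphi(w_q)=w_{q'}$.

Over the quotient field $Q$ of $R$ we have
$V_q\otimes Q=(E_q\otimes Q)\oplus Qu_q$. Extend $\varphi$ to a $Q$-linear
map $\psi:V_q\otimes Q\to V_{q'}\otimes Q$ by setting $\psi(u_q)=u_{q'}$.
Then $\pi\psi=\pi$, and $\varphi(w_q)=w_{q'}$ gives $\psi(v_q)=v_{q'}$.
For $a\in V_q$, the elements $xa-\pi(a)u_q$ and $ya-\pi(a)v_q$ belong to
$E_q$. So both $x\psi(a)$ and $y\psi(a)$ belong to
$V_{q'}\subseteq R^{n+1}$. Since $x,y$ is a regular sequence on $R$, it
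follows that $\psi(a)\in R^{n+1}$. Thus $\psi(a)\in V_{q'}$.
\end{proof}

\section{An equation for the finite extension}
\label{equation}

Here the dimension is arbitrary and no finite field is needed. For an
$\NN$-graded domain $R$, let $\Omega$ be an algebraic closure of the
quotient field $Q$. Let $L\subseteq Q$ be the field of fractions of
homogeneous elements of equal degree, and let $\Lbar$ be its algebraic
closure in $\Omega$. For the trivial grading $R=R_0$ we have
$\Lbar=\Omega$.

\begin{proposition}\label{solution}
Let $R$ be a normal Noetherian $\NN$-graded domain of characteristic $p$,
and let $f,f_1,\ldots,f_n$ be non-zero and homogeneous. Suppose that for
some $q<q'$ there is an $R$-linear map $\psi:V_q\to V_{q'}$ with
$\pi\psi=\pi$. Then there are $z_1,\ldots,z_n\in\Lbar$ with
$z_1+\cdots+z_n=1$ such that every $z_if/f_i$ is integral over $R$.
\end{proposition}

\begin{proof}
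Put $g_i=f/f_i$ and $r=q'/q\geq 2$. Grade $V_q$ by giving
$(a_0,\ldots,a_n)$ degree $m$ when $a_0\in R_m$ and
$a_i\in R_{m+q\deg g_i}$ for $i\geq 1$, and grade $V_{q'}$ likewise. Since
$\pi$ preserves degrees, we may replace $\psi$ by its homogeneous
component of degree zero. We extend $\psi$ linearly to
$V_q\otimes\Omega$.

Let $e_0,\ldots,e_n$ be the standard basis of $Q^{n+1}$. The vectors
$$b_j=e_0+g_j^qe_j\quad\text{and}\quad b_j'=e_0+g_j^{q'}e_j
\qquad(1\leq j\leq n)$$
form bases of $V_q\otimes Q$ and $V_{q'}\otimes Q$, and they have degree
zero. Hence $\psi(b_j)=\sum_im_{ij}b_i'$ with $m_{ij}\in L$. Applying
$\pi$ gives $\sum_im_{ij}=1$ for each $j$. We claim that the system
\begin{equation}\label{system}
\sum_{j=1}^n\zeta_j=1,\qquad
\zeta_i^r=\sum_{j=1}^nm_{ij}\zeta_j\quad(1\leq i\leq n)
\end{equation}
has a solution in $\Lbar$. Indeed, the $n$ forms
$$Z_0-\sum_{j=1}^nZ_j,\qquad
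Z_i^r-Z_0^{r-1}\sum_{j=1}^nm_{ij}Z_j\quad(1\leq i\leq n-1)$$
have a common zero in $\PP^n(\Lbar)$. At this point $Z_0\neq 0$, because
$Z_0=0$ would force all coordinates to vanish. Setting $Z_0=1$ solves all
equations of \eqref{system} except possibly the one for $i=n$. That one
follows from the others, as $\sum_i\zeta_i^r=1=\sum_{i,j}m_{ij}\zeta_j$.

Let $s=\sum_j\zeta_jb_j$. Its coordinates are $s_0=1$ and
$s_i=\zeta_ig_i^q$, and \eqref{system} gives
\begin{equation}\label{fixed}
\psi(s)=\sum_{i=1}^n\zeta_i^rb_i'=(s_0^r,\ldots,s_n^r) .
\end{equation}
Let $\fop$ be a prime of $R$ of height one. The module $R^{n+1}/V_q$ is
isomorphic to an ideal, so it becomes free over the discrete valuation
ring $R_\fop$. Hence $(V_q)_\fop$ is a direct summand of $R_\fop^{n+1}$,
and $\psi$ is the restriction of a matrix with entries in $R_\fop$. By
\eqref{fixed}, each $s_i^r$ is then an $R_\fop$-linear combination of
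$s_0,\ldots,s_n$. Since $r\geq2$, induction on the degree shows that the
monomials with all exponents less than $r$ span $R_\fop[s_0,\ldots,s_n]$
over $R_\fop$. So $s_i$ is integral over $R_\fop$, and its minimal
polynomial over $Q$ has coefficients in $R_\fop$.

Because $R=\bigcap_\fop R_\fop$, each $s_i$ is integral over $R$. Take
$z_i=\zeta_i^{1/q}\in\Lbar$. Then $\sum_iz_i=1$, and $z_ig_i$ is integral
over $R$, since its $q$-th power is $s_i$.
\end{proof}

\section{Equality of the closures}
\label{closures}

It remains to pass to a finite field and to the normalization.

\begin{theorem}\label{main}
Let $K$ be an algebraic extension of $\FF_p$, for example
$K=\overline{\FF}_p$, and let $R$ be a two-dimensional domain of finite
type over $K$.
\begin{enumerate}
\item[(i)] If $R$ is $\NN$-graded and $I$ is a homogeneous ideal, then
$$I^*=I^{\gr}=I^+ .$$
\item[(ii)] For every ideal $I$ of $R$ we have $I^*=I^+$.
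\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) is part (i) for the trivial grading, so we prove (i). The
inclusion $I^{\gr}\subseteq I^+$ is immediate. If $f\in IS$ for a finite
extension domain $S$, choose an $R$-linear map $\lambda:S\to R$ with
$\lambda(1)\neq0$. Applying it to $f^q\in I^{[q]}S$ gives
$\lambda(1)f^q\in I^{[q]}$. Thus $I^+\subseteq I^*$, and we must show
$I^*\subseteq I^{\gr}$. We may assume $I\neq 0$ and choose non-zero
homogeneous generators $f_1,\ldots,f_n$ of $I$.

The ideal $I^*$ is homogeneous. Indeed, if $cf^q\in I^{[q]}$ for all $q$,
the same holds for the components of highest degree of $c$ and $f$, and we
can subtract that component from $f$ and repeat.

Let $f\in I^*$ be non-zero and homogeneous, and let $c\neq 0$ satisfy
$cf^q\in I^{[q]}$ for all $q$. A homogeneous presentation of $R$ and the
elements $c,f,f_1,\ldots,f_n$ involve only finitely many coefficients from
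$K$, and these generate a finite field $k$. So $R=R'\otimes_kK$ for a
graded subring $R'$ of finite type over $k$ containing these elements. The
domain $R'$ has dimension two, and $cf^q\in(f_1^q,\ldots,f_n^q)R'$ by
faithful flatness. Its normalization $R''$ is finite over $R'$ and is
$\NN$-graded, with the same field of fractions of degree zero
\cite[Chapter V, \S1.8]{bourbaki}. In $R''$ we still have
$f\in(f_1,\ldots,f_n)^*$. Propositions \ref{map} and \ref{solution},
applied to $R''$, yield $z_1,\ldots,z_n\in\Lbar$ with sum $1$ such that
$h_i=z_if/f_i$ is integral over $R''$, hence over $R'$ and over $R$. We
have
$$f=h_1f_1+\cdots+h_nf_n .$$

Inverting the non-zero homogeneous elements of $R$ gives either $L$ or
$L[t,t^{-1}]$, with $t$ homogeneous and transcendental over $L$.
Accordingly $R$ is a graded subring of the graded domain $G=\Lbar$ or
$G=\Lbar[t,t^{-1}]$, where $\Lbar$ has degree zero. The $h_i$ are
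homogeneous elements of $G$. Adjoin them to $R$, doing so for each $f$ in
a finite set of homogeneous generators of $I^*$. The result is a graded
domain $S\subseteq G$, finite over $R$, with $I^*\subseteq IS$. The
degrees in $S$ are bounded below and $S$ has no nilpotents, so $S$ is
$\NN$-graded. Therefore $I^*\subseteq I^{\gr}$.
\end{proof}

\begin{remark}
The essential use of both hypotheses is the count in Proposition
\ref{map}. In dimension two the syzygy modules $E_q$ are projective over
$A$, which fixes the dimension of $\overline{E}_q$. Over a finite field
there are then only finitely many possibilities for
$(\overline{E}_q,\overline{w}_q)$. The hypothesis on the field cannot be
dropped: the example of \cite{brennermonsky} is a two-dimensional graded
domain over $\overline{\FF}_2(t)$ with a homogeneous ideal for which
$I^*\neq I^+$. In higher dimension $E_q$ need not be Cohen--Macaulay, and
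the count gives no answer to the question of Brenner and Monsky.
\end{remark}

\end{document}
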